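\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newcommand{\head}[1]{\bigskip\begin{center}{\Large\bf #1}\end{center}}
\newcommand{\step}[1]{\medskip\noindent STEP #1.}
\newcommand{\G}{\mathcal G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\dd}{\mathsf d}

\title{Comparability in Bruhat Order:\\ an Asymptotic Formula with a Power-Saving Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that the number of comparable pairs in the strong Bruhat order on $S_n$ is $(n!)^2$ times the exponential of a quadratic polynomial in $\log n$, with relative error $O(n^{-c})$. A formula of the same kind holds for every moment of the number of permutations below a random permutation.
\end{abstract}

\head{Introduction}

For $\pi,\sigma\in S_n$, write $\pi\le\sigma$ if $\sigma$ can be turned into $\pi$ by repeatedly exchanging two entries that are out of order. This is the (strong) Bruhat order. Put $F_\pi(i,j)=|\{r\le i:\pi(r)\le j\}|$. The $(0,1)$-matrix criterion \cite[Theorem 2.1.5]{BB} says that $\pi\le\sigma$ exactly when $F_\pi\ge F_\sigma$ everywhere.

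Let $\pi,\sigma$ be independent and uniform. Hammett and Pittel \cite{HP} proved that $c_1(0.708)^n\le P(\pi\le\sigma)\le c_2n^{-2}$. Boretsky et al.\ \cite{Bo} raised the lower bound to $\exp(-O(\sqrt n\log^{3/2}n))$. Christo and Michelen \cite[Theorem 1]{CM} then proved that, for large $n$,
\begin{equation}\label{CM}
e^{-c_1\log^2n}\le P(\pi\le\sigma)\le e^{-c_2\log^2n},\qquad c_1,c_2>0 .
\end{equation}
They conjectured that $-\log P(\pi\le\sigma)/\log^2n$ converges, and that its limit is the persistence exponent of the Brownian sheet. We obtain the probability itself, with a polynomially small relative error.

\begin{Thm}\label{T1}
There are constants $\alpha,\gamma,c>0$ and $\beta\in\RR$ such that
\[
P(\pi\le\sigma)=\gamma\,n^{\beta}e^{-\alpha\log^2n}\left(1+O(n^{-c})\right).
\]
\end{Thm}

\noindent This is the case $k=1$ of the next result.

\begin{Thm}\label{T2}
Fix $k\ge1$, and let $\pi_1,\dots,\pi_k,\sigma\in S_n$ be independent and uniform. There are $\alpha_k,\gamma_k,c_k>0$ and $\beta_k\in\RR$ such that
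\[
P_n:=P(\pi_1,\dots,\pi_k\le\sigma)=E\left[\left(\frac{|\{\pi:\pi\le\sigma\}|}{n!}\right)^k\right]
=\gamma_k\,n^{\beta_k}e^{-\alpha_k\log^2n}\left(1+O(n^{-c_k})\right).
\]
\end{Thm}

\noindent We do not evaluate the constants, and the exponent $c_k$ that the proof gives is very small.

Here is the idea. Remove about $\sqrt n$ rows or columns from each side of the permutation matrices. What remains is nearly Gaussian, and its constraints cost a fixed amount per unit of logarithmic area. If the vertical and horizontal strips did not interact, we could exchange horizontal strips between matrices of two sizes. That would force $\log P_n$ to be quadratic in $\log n$. The strips do interact near their intersections, where the Gaussian approximation also fails. We remove both effects by a sequence of random acceptance tests. A test at logarithmic distance $t$ from the intersections fails with probability exponentially small in $t$, and after a failure we try wider strips. There is room for order $\log n$ attempts, and this gives the power saving.

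The view of the criterion as a persistence problem, and the covering argument in Lemma \ref{cand}, come from \cite{CM}. Lemma \ref{couple} combines a coupling of Langevin diffusions, as in \cite{FS}, with the exponential weights of \cite{CT}. The tests follow the regeneration method for one-dimensional Gibbs states \cite{La}. The principle that a one-dimensional boundary should not obstruct mixing appears in \cite{MOS}.

\head{Preliminaries}

Draw the $k+1$ permutations on one $n\times n$ board in $k+1$ colors, with a mark in column $i$ and row $\pi(i)$. The marks of the $\pi_a$ are \emph{crosses} and those of $\sigma$ are \emph{balls}. Let $F$ be the tuple of counting functions and let $Z=(F_{\pi_a}-F_\sigma)_{a\le k}$. Inequalities and minima of vectors are coordinatewise. Put $A(S)=\{Z\ge0\text{ on }S\}$, and write $A$ when $S$ is the whole board.

Marks in the same row are regarded as lying at slightly different heights, in order of color, with the ball highest. Columns are treated likewise. This does not affect $A$. A reflection of the board preserves the description of $Z$, with crosses and balls trading roles. \emph{Every construction described at the southwest corner is repeated, by reflection, at the other three corners.}

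We use three basic facts.

\emph{Rematching.} Given $F$ off the interiors of disjoint rectangles, we know which rows and columns of each rectangle are occupied by each color. The matchings between them are independent and uniform. So counts in subrectangles are conditionally hypergeometric.

\emph{Correlation.} Events that increase with each $F_{\pi_a}$ and decrease with $F_\sigma$ are positively correlated \cite{JLL}. Indeed, let $r_i$ be the rank of $\pi(i)$ among $\pi(1),\dots,\pi(i)$. Then $F_\pi(i-1,j)=F_\pi(i,j)-1\{r_i\le F_\pi(i,j)\}$. So $F_\pi$ increases with the independent $r_i$, and Harris's inequality applies.

\emph{Tails.} By Bernstein's inequality for sampling without replacement, a hypergeometric variable $N$ with mean $\mu$ satisfies
\begin{equation}\label{tail}
P\left(|N-\mu|>m\sqrt{\mu+1}\right)\le2e^{-m/3},\qquad m\ge1 .
\end{equation}
Call a rectangle of area $\mu n$ \emph{$m$-regular} if each color's count in it is within $m\sqrt{\mu+1}$ of $\mu$. Suppose that $\mu\ge 10m^2$, and that a subrectangle takes fractions $\xi,\eta$ of the two sides. If the rectangle and its two bands through the subrectangle are $m$-regular, then the mean count in the subrectangle after rematching is
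\begin{equation}\label{mean}
\frac{\left(\xi\mu+O(m\sqrt{\xi\mu+1})\right)\left(\eta\mu+O(m\sqrt{\eta\mu+1})\right)}{\mu+O(m\sqrt\mu)} .
\end{equation}

Put $\Pi(L)=\log P_{\lfloor e^L\rfloor}$. Our task reduces to the following statement.

\begin{Lem}\label{key}
For each $\tau\in[1,2]$ and all large $\ell$ there is $\kappa=\kappa(\ell,\tau)$ such that
\[
\Pi(L+h)-2\Pi(L)+\Pi(L-h)=-\kappa h^2+O(e^{-c\ell})
\]
whenever $L,h\in\tau\ZZ$, $h\ge0$ and $L\pm h\in[\ell,1.01\ell]$. The constants depend only on $k$.
\end{Lem}

\begin{proof}[Proof that Lemma \ref{key} implies Theorem \ref{T2}]
On $\tau\ZZ\cap[\ell,1.01\ell]$, let $g$ be $\Pi(L)+\kappa L^2/2$ minus the affine function with the same two end values. Let $L$ maximize $|g|$, and let $h$ be its distance to the nearer end. The lemma gives $2|g(L)|\le|g(L)|+O(e^{-c\ell})$. So $\Pi$ is within $O(e^{-c\ell})$ of a quadratic on this set.

Take $\ell=1.005^j$. Consecutive intervals overlap, so the coefficients of consecutive quadratics differ by $O(e^{-c\ell})$. Summing, we get a quadratic $g_\tau$ with $\Pi=g_\tau+O(e^{-c'L})$ on $\tau\ZZ$, uniformly in $\tau$. For rational $\tau$, the set $\tau\ZZ\cap\ZZ$ is infinite, so $g_\tau=g_1$. Every large $n$ equals $\lfloor e^L\rfloor$ for a rational $L$, and $L\in\tau\ZZ$ for some rational $\tau\in[1,2]$. This proves the formula, and \eqref{CM} gives $\alpha_k>0$.
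\end{proof}

Fix $\tau$. Choose a small absolute constant $\epsilon>0$, then a large constant $t_0\in\tau\ZZ$, and let $\ell\to\infty$. The \emph{scales} are $t=t_0,2t_0,4t_0,\dots,T$, where $T$ is the last such number not exceeding $10^{-4}\ell$. Put $t^+=2t$ for $t<T$, and $T^+=\infty$. Let $\delta_t$ be the largest number $\tau2^{-j}$ not exceeding $e^{-\epsilon t}$, and put
\[
b_t=\tau\lceil\epsilon t/\tau\rceil,\qquad m_t=\delta_t^{-1/20},\qquad M=\ell^3 .
\]
The exponents in factors $\delta_t^{-O(1)}$ are absolute, and $\epsilon$ is chosen so that each such factor is at most $e^{t/1000}$. Until the last part of the proof, the constants $c,C$ do not depend on $t_0$.

A \emph{cut} is a pair $U,V\in\tau\ZZ\cap[0.48\ell,0.52\ell]$.

\head{Proof of Theorem \ref{T2}, the Gaussian model}

Fix a cut. The \emph{offsets} of $p=(u,v)\in\RR^2$ are $u'=U-|u|$ and $v'=V-|v|$. Define the grids
\[
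\G_t=\{p\in\delta_t\ZZ^2:\ u',v'\ge-b_t,\ \ t\le\max(u',v')<t^+\},\qquad \G=\bigcup_t\G_t .
\]
Define $\overline\G_t$ in the same way, but allow $\max(u',v')=t^+$. All these sets lie in $\Lambda=\{p\in\delta_T\ZZ^2:u',v'\ge-b_T\}$.

Let $G$ consist of $k+1$ independent Ornstein--Uhlenbeck sheets on $\Lambda$. These are centered Gaussian fields with covariance $e^{-|p-q|/2}$, where $|p-q|$ is the $\ell^1$ distance. For $x\in\RR^{k+1}$ put $\dd x=(x^a-x^{k+1})_{a\le k}$. For $p\in\G_t$ put
\[
z_p=2\delta_t^{1/4}e^{(u'_-+v'_-)/2},\qquad\text{where } u_-=\max(-u,0).
\]
Given $H:\G\to\RR^k$, let
\[
\Psi(H)=\log P\left(\dd G_p+H_p\ge z_p\text{ for all }p\in\G\right),
\]
and let $\nu_H$ be the law of $G$ given this event. We also need the cutoffs
\[
[x]_t=\max_{p\ne q\in\overline\G_t}\max\left(|x_p|,\frac{|x_p-x_q|}{|p-q|^{1/2}}\right),\qquad
\chi_t(x)=\min\left(1,\left(2-\frac{[x]_t}{m_t}\right)_+\right),\qquad\chi=\prod_t\chi_t .
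\]

The strips will act on the center through two arrays $H,H'$. Call $(H,H')$ \emph{valid} if, for all $t$ and $p\in\G_t$,
\begin{equation}\label{valid}
|H_p|\le\delta_t^{-1}e^{-u'/2},\qquad H_p\ge z_p-1\ \text{ if }v'\ge t,\qquad H_p=0\ \text{ if }u'>T,
\end{equation}
and $H'$ satisfies the same conditions with $u',v'$ exchanged. Their interaction is
\begin{equation}\label{Gamma}
\Gamma=\Psi(H+H')+\log\nu_{H+H'}(\chi)-\Psi(H)-\Psi(H')+\Psi(0).
\end{equation}
Arrays for different cuts are compared by means of offsets.

\begin{Lem}\label{gauss}
For valid pairs the following hold.
\begin{enumerate}
\item[(a)] $\Gamma=O(1)$.
\item[(b)] If two pairs, possibly for different cuts, agree at all scales up to $t<T$, then their values of $\Gamma$ differ by $O(e^{-ct})$.
\item[(c)] There are a number $\kappa$ independent of the cut, and functions $\varphi_V$ and $\varphi'_U$ independent of $U$ and of $V$ respectively, such that
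\[
\Psi(H)+\Psi(H')-\Psi(0)=-\kappa UV+\varphi_V(H)+\varphi'_U(H')+O(e^{-cT}).
\]
\end{enumerate}
\end{Lem}

We first prove a decay estimate. Let $Q$ be the inverse covariance of $G$. For $0\le\vartheta\le1$ put $Q_\vartheta=\vartheta Q+(1-\vartheta)I$ and $\|x\|^2=\langle x,Q_\vartheta x\rangle$. A \emph{system} is the probability measure proportional to $e^{-\|x\|^2/2}$ on $\prod_{p\in\Lambda}K_p$. Here each $K_p\subseteq\RR^{k+1}$ is a point or a closed convex set with nonempty interior. Let $W_p$ be multiplication by $q\mapsto e^{-|p-q|/40}$.

\begin{Lem}\label{couple}
For every array $\phi$, the systems with sets $(K_q)$ and $(K_q+\phi_q)$ have a coupling $(x,x')$ such that $E\|W_p(x'-x)\|^2\le16\|W_p\phi\|^2$ for all $p$.
\end{Lem}

\begin{proof}
Write $W=W_p$. We claim that
\begin{equation}\label{CT}
\left|\langle Wx,Q_\vartheta W^{-1}y\rangle-\langle x,Q_\vartheta y\rangle\right|\le\tfrac12\|x\|\,\|y\| .
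\end{equation}
It suffices to take $\vartheta=1$. Put $\delta=\delta_T$ and $\rho=e^{-\delta/2}$. In one dimension the inverse covariance is $\nabla^*\nabla$, where $(\nabla x)_0=x_0$ and $(\nabla x)_j=(x_j-\rho x_{j-1})/\sqrt{1-\rho^2}$. Row sums of the covariance give $\|\nabla^{-1}\|_{\rm op}^2\le(1+\rho)/(1-\rho)$. Hence $W^{\pm1}\nabla W^{\mp1}=(I+R)\nabla$ with
\[
\|R\|_{\rm op}\le(e^{\delta/40}-1)\,\rho/(1-\rho)\le1/20 .
\]
In two dimensions $Q$ and $W$ are tensor products, and $1.05^4-1<1/2$. This proves \eqref{CT}.

Replace each constraint by the penalty $N\operatorname{dist}(x_q,K_q)^2$. Run the two stationary Langevin diffusions with the same Brownian motion, and put $y=x'-\phi-x$. The gradient of each penalty is monotone and involves only one site. So, by \eqref{CT},
\[
\tfrac12\tfrac{d}{ds}|Wy|^2\le-\langle W^2y,Q_\vartheta(y+\phi)\rangle\le-\tfrac12\|Wy\|^2+\tfrac32\|Wy\|\,\|W\phi\|\le-\tfrac14\|Wy\|^2+\tfrac94\|W\phi\|^2 .
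\]
Average over a long time, and take weak limits as the time and then $N$ tend to infinity. The resulting coupling has $E\|Wy\|^2\le9\|W\phi\|^2$ for every $p$. The triangle inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gauss}]
STEP 1. \emph{Locality.} Consider systems whose constraints are those of $\nu_H$, with $|H|\le\delta_T^{-O(1)}$. The dimension, the norms of $Q_\vartheta^{\pm1}$, and the norm of some feasible point are all $\delta_T^{-O(1)}$. By strong log-concavity, so are the second moments.

Suppose that two such systems, possibly for different cuts, coincide up to translation within distance $T/2$ of certain sites. Condition on all coordinates outside that region. Since $Q_\vartheta$ links only neighbors, the conditional laws differ only through the pinned values on the border. Lemma \ref{couple} couples them so that, at the given sites,
\begin{equation}\label{local}
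E|x_p-x'_p|^2\le\delta_T^{-O(1)}e^{-T/40}.
\end{equation}

The logarithm of the normalizing integral is a sum of one-site terms at $\vartheta=0$. Its derivative in $\vartheta$ is $-\frac12\sum_pE[x_p\cdot((Q-I)x)_p]$. Apply \eqref{local} to each term, with and without the constraints. We find that, up to $O(e^{-cT})$, $\Psi(H)$ is a sum over $p\in\Lambda$ of one fixed function of the \emph{environment} of $p$. By this we mean the shape of $\Lambda$ and the constraints within distance $T$ of $p$, up to translation.

Suppose that $H$ vanishes for $u'>T$. Increasing $U$ inserts lattice columns in the middle and preserves all old environments. Each new column contributes an amount that is affine in $V$ and independent of $U$ and $H$. Thus
\[
\Psi(H)=-\kappa UV+\kappa'U+\psi_V(H)+O(e^{-cT}).
\]
This formula, its case $H=0$, and its transpose give (c).

\step2 \emph{The mixed difference.} Now take $\vartheta=1$. For $p\in\G_t$ put $\delta_p=\delta_t$, and let $\phi_p$ be the product of two tent functions of height $1$ and half-width $\delta_p$ centered at $p$. It vanishes at the other points of $\G$. The formula for $\nabla$ gives $\|W_q^{\pm1}\phi_p\|\le C\delta_p^{-1}e^{\mp|p-q|/40}$.

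Translating the variable of integration shows that $\partial\Psi/\partial H^a_p=\nu_H(\langle x^a,Q\phi_p\rangle)$. By \eqref{CT},
\[
|\langle x'^a-x^a,Q\phi_p\rangle|\le\tfrac32\|W_p(x'-x)\|\,\|W_p^{-1}\phi_p\| .
\]
So Lemma \ref{couple} shows that $\partial\Psi/\partial H_p^a$ is Lipschitz in $H_q$, with constant $C\delta_p^{-1}\delta_q^{-1}e^{-|p-q|/40}$. Consequently
\[
\Psi(H+H')-\Psi(H)-\Psi(H')+\Psi(0)
\]
telescopes into terms of size at most $C|H_p||H'_q|\delta_p^{-1}\delta_q^{-1}e^{-|p-q|/40}$.

Let $t$ be the larger of the scales of $p$ and $q$. Then $t\le(u'_p)_++(v'_q)_++|p-q|$. By \eqref{valid}, the terms with a given $t$ sum to at most $\delta_t^{-O(1)}e^{-t/40}$. So the mixed difference is bounded, and it changes by $O(e^{-ct})$ if $H,H'$ are set to zero at the scales above $t$. After that change, Step 1 shows that it is independent of the cut up to $O(e^{-cT})$.

\step3 \emph{The cutoff.} Validity gives $z_p-H_p-H'_p\le2$. Let $\phi$ have first $k$ coordinates $|u'|+|v'|$ and last coordinate $0$. Translate the constraints of $\nu=\nu_{H+H'}$ by $-\phi$. They now hold if $\dd G_p\ge2-t$ on each $\G_t$, an event of probability at least $1/2$. So the translated system has density at most $2$ with respect to $G$. Under it, Gaussian tails give $[x]_t\le m_t/2$ with probability $1-O(e^{-t})$.

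Every array $y$ satisfies $|y_p|\le\|y\|$ and $|y_p-y_q|\le|p-q|^{1/2}\|y\|$. Also $\|W_p\phi\|=O(t)$ on $\overline\G_t$, a set covered by $O(t^2)$ unit squares. Lemma \ref{couple} therefore couples $\nu$ to the translated system with $E[x'-x]_t^2=O(t^4)$. Hence $\nu(\chi_t<1)=O(e^{-ct})$, and $\nu(\chi)\ge1/2$. This completes (a).

For (b), we may replace $\chi$ by $\prod_{t'<t}\chi_{t'}$ at a cost $O(e^{-ct})$. This product depends on $\delta_t^{-O(1)}$ coordinates, all with offsets at most $t$, and is $\delta_t^{-O(1)}$-Lipschitz. By Lemma \ref{couple} and the tent functions, changing valid data above scale $t$ moves each of these coordinates by at most $\sum_{t'>t}\delta_{t'}^{-O(1)}e^{-t'/80}$ in mean. So we may assume that the two pairs agree at all scales below $T$, and then \eqref{local} applies.
\end{proof}

\head{Proof of Theorem \ref{T2}, the strips and the center}

Let $L=U+V\in[\ell,1.01\ell]$ and $n=\lfloor e^L\rfloor$. For $u\le-0.4\ell$ put $\varrho(u)=\varsigma(u)=e^u$. For $-0.4\ell<u\le0$ put $\varrho(u)=1/(1+e^{-u})$ and $\varsigma=\varrho(1-\varrho)$. Let $\iota(u)=\lfloor e^L\varrho(u)\rfloor$. Extend to $u>0$ by
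\[
\varrho(u)=1-\varrho(-u),\qquad\varsigma(u)=\varsigma(-u),\qquad\iota(u)=n-\iota(-u).
\]
Choose $\zeta=\tau2^{-j}$ of order $e^{-0.3\ell}$, independently of $L$. The points of $\iota(\zeta\ZZ)$ divide the rows and the columns into \emph{blocks}. Put $\lambda(i,j)=i(n-i)j(n-j)/n^3$, which is the order of the variance of $F(i,j)$.

Let $i_0=\iota(-U)=\lfloor e^V\rfloor$ and $j_0=\iota(-V)=\lfloor e^U\rfloor$. The first and the last $i_0$ columns are the \emph{vertical strips}. The first and the last $j_0$ rows are the \emph{horizontal strips}. The rest of the board is the \emph{center}. Let $\mathcal E$ be the event that the four intersections of strips have no marks. In terms of falling factorials,
\begin{equation}\label{empty}
P(\mathcal E)=\left((n-2j_0)_{2i_0}/(n)_{2i_0}\right)^{k+1}=e^{-4(k+1)}\left(1+O(n^{-1/3})\right).
\end{equation}
In this section we condition on $\mathcal E$. For each color, the vertical strips, the horizontal strips and the matching in the center are then independent and uniform.

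A column $i\le i_0$ is \emph{shallow} for the row block $J=(\iota(v),\iota(v+\zeta)]$, $v<0$, if $ie^{v}\le e^{\ell/100}$. A mark is shallow if its column is shallow for its block. Put
\[
\underline Z(i,J)=\left(F_{\pi_a}(i,\iota(v))-F_\sigma(i,\iota(v+\zeta))\right)_{a\le k},
\]
a lower bound for $Z(i,\cdot)$ on $J$.

The \emph{record} of the vertical strips gives the block of the mark of each color in each of their columns. It also gives the vertical order of the shallow marks in each block of each strip. Under the \emph{ideal law} the blocks are chosen independently, with probabilities proportional to the increments of $\varrho$ on $[-V,V]$, and the orders are uniform. This law depends on $V$ but not on $U$. A record is \emph{good} if:
\begin{itemize}
\item for each strip, color and interval of blocks, the count is within $2M\sqrt{\mu+1}$ of its ideal mean $\mu$;
\item there are at most $e^{\ell/50}$ shallow marks;
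\item $\underline Z(i,J)\ge0$ whenever $i$ is not shallow for $J$.
\end{itemize}
A good record determines whether $Z\ge0$ in a strip between two given block boundaries. Records of the horizontal strips are defined by transposition.

\begin{Lem}\label{record}
The probability of a good record is $1+O(n^{-1/10})$ times its ideal probability.
\end{Lem}

\begin{proof}
For one color, a choice of blocks with counts $N_J$ has probability $\prod_J(|J|)_{N_J}/(n-2j_0)_{2i_0}$. For $N\le w/2$,
\[
\log(w)_N=N\log w+w\psi(N/w)+O(N/w),\qquad\psi(s)=\int_0^s\log(1-r)\,dr .
\]
Expand $\psi$ about $2i_0/(n-2j_0)$. The constant terms cancel against the denominator and the linear terms sum to zero. Put $\mu_J=2i_0|J|/(n-2j_0)$. Including the rounding of $|J|$, the logarithm of the ratio to the ideal probability is
\[
O\Big(\sum_J\frac{N_J+(N_J-\mu_J)^2}{|J|}\Big)=O\Big(M^2\sum_J\frac{N_J+\mu_J}{|J|}\Big)=O\Big(\frac{M^3\ell\,i_0}{n\zeta}\Big)=O(n^{-1/10}).
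\]
For the second equality, group the blocks by the integer part of $v$.

Now let a block of width $w$ hold $r_1$ and $r_2$ shallow marks from the two strips. Count weakly increasing assignments of rows for an upper bound, and assignments of distinct rows for a lower bound. Each pair of orders then has probability $(1+O((r_1+r_2)^2/w))/(r_1!r_2!)$. Since $w\ge c\zeta j_0\ge ce^{0.18\ell}$, these errors sum to $O(n^{-1/10})$.
\end{proof}

We next place $\G$ in the center. The coordinate $u\le0$ goes to the column $\iota(u^*)$, where $u^*$ is $\log(e^u+e^{-U})$ rounded down to $\zeta\ZZ$. Rows are treated likewise. This column $i$ satisfies
\[
\log\frac{i-i_0}{n-i_0-i}=u+O(n^{-1/4}).
\]
For good records the same holds if we count only the columns occupied in the center by one color.

Let $C_t$ be the union of the four corner rectangles of the center that reach to offsets $(t,t)$, and let $C_\infty$ be the center. The lines of $\overline\G_t$ divide the \emph{shell} $C_{t^+}\setminus C_t$ into closed \emph{boxes}. Assign each box to the most southwestern of its corners not on the boundary of the center. This is a point of $\G_t$. Put
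\[
\hat\lambda_p=e^L\varsigma(u)\varsigma(v),\qquad\lambda_p=\hat\lambda_pe^{u'_-+v'_-}.
\]
Then $\hat\lambda_p=e^{u'+v'}$ in $C_T$, and $\lambda\asymp\lambda_p\ge ce^t$ on the boxes assigned to $p\in\G_t$.

Let $\hat F(i,j)$ count the marks of each color in $(i_0,i]\times(j_0,j]$, and let $\hat Z=\dd\hat F$. Then
\begin{equation}\label{split}
Z(i,j)=\hat Z(i,j)+Z(i_0,j)+Z(i,j_0).
\end{equation}
For $p\in\G$ put
\[
x_p=\hat\lambda_p^{-1/2}\left(F(p)-E[F(p)\mid\text{strips}]+\xi_p\right),
\]
where the coordinates of the $\xi_p$ are independent and uniform on $[-\frac12,\frac12]$. Here $F(p)$ and $\hat F(p)$ have the same deviation from their conditional means, up to sign at the reflected corners. In the closure of $C_T$ we replace the conditional mean of $\hat F(p)$ by $e^{u'+v'}$, so that the definition does not involve $n$. For good records this changes the mean by $o(1)$.

Let $\sqrt{\hat\lambda_p}\,H_p$ be the minimum of $Z(i_0,\cdot)$ at the row of $p$ and of $\underline Z(i_0,J)$ over the row blocks $J$ of the boxes assigned to $p$. If $u'>T$, put $H_p=0$ instead. Define $H'$ by transposition. Thus $H$ is a function of $V$ and the vertical record, and $H'$ is a function of $U$ and the horizontal record.

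Let $\mathcal S_t$ be the event that each coordinate of $\hat Z$ oscillates by at most $\delta_t^{1/4}\sqrt{\lambda_p}$ on each box assigned to each $p\in\G_t$. For good records,
\begin{equation}\label{imply}
\mathcal S_t\ \text{ and }\ \dd x+H+H'\ge z\text{ on }\G_t\quad\Longrightarrow\quad Z\ge0\text{ on the closed shell}.
\end{equation}
This follows from \eqref{split}, since $z_p\sqrt{\hat\lambda_p}$ is twice the permitted oscillation. The spare half covers $\xi_p$. For $t=T$ it also covers the strip terms set to zero, which are $O(Me^{-T/2}\sqrt{\lambda_p})$, and the differences between the conditional means of $\hat F(p)$ for two colors, which are $O(n^{-1/5}\sqrt{\lambda_p})$.

Let $\mathcal F_t$ be generated by $F$ off the interior of $C_t$ and by $x$ at the scales $\ge t$. Let $f_t$ be the density of $x$ on $\G_t$ given $\mathcal F_{t^+}$. Let $g_t$ be the density of $G$ on $\G_t$ given that $G=x$ at the larger scales.

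\begin{Lem}\label{llt}
Suppose that $[x]_t\le2m_t$. If $t=T$, suppose also that the records are good.
\begin{enumerate}
\item[(a)] $f_t=g_t\,(1+O(e^{-t/4}))$.
\item[(b)] If $t=T$, or if $[x]_{2t}\le2m_{2t}$ and $\mathcal S_{2t}$ holds, then $P(\mathcal S_t\mid\mathcal F_{t^+},x|_{\G_t})\ge1-e^{-t}$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) For each color, expose the points of $\G_t$ in order of decreasing $u'+v'$. For $p$, take the rectangle from the corner of the center to the grid lines just beyond $p$. If $u=0$ or $v=0$, let it span the center in that direction. No earlier point is interior to it, and the margins of the $2\times2$ table into which $p$ splits it are known. So the table is hypergeometric.

Give its entries nominal means proportional to area. Use the coordinates $e^{u'},e^{v'}$ if $t<T$, and the occupied columns and rows of the center if $t=T$. Let $\mathrm{Po}$ denote a Poisson probability with the corresponding nominal mean. The conditional probability of the table is
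\[
\frac{\mathrm{Po}(\text{total})\prod\mathrm{Po}(\text{entries})}{\prod\mathrm{Po}(\text{row sums})\prod\mathrm{Po}(\text{column sums})}.
\]
Each mean is at least $\delta_t^{O(1)}e^t$, and each count is within $\delta_t^{-O(1)}$ standard deviations of it. By Stirling's formula we may replace each factor by a normal density, and move its argument by $O(1)$, with relative error $\delta_t^{-O(1)}e^{-t/2}$. There are $\delta_t^{-O(1)}$ factors in all.

The new expression is the density of the same table for white noise, given its margins. By the Markov property, the product over $p$ is the conditional density of a Brownian sheet. For $t=T$ the sheet is tied down on the boundary of the center. After standardization these are Ornstein--Uhlenbeck sheets, in logarithmic and logistic coordinates respectively. For $t<T$ we get exactly $g_t$. For $t=T$ the coordinates and the logarithms of the variances are off by $O(n^{-1/4})$, which gives a further relative error $\delta_T^{-O(1)}n^{-1/4}$.

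(b) Write $\delta=\delta_t$, and fix a point $q$ in a box. The conditional law is invariant under permuting the occupied columns of $C_{t^+}$ between two consecutive grid lines, and likewise the rows. Let $s_a,s'_a$ be the fractions of those columns and rows, for color $a$, that precede $q$. The conditional mean of $\hat F_a(q)$ is then the bilinear interpolation of the four corner values at $(s_a,s_a')$.

Let $t<T$, and let $\lambda'$ be the order of $\lambda$ on the top side of $C_{2t}$ above the box. By the hypotheses at scale $2t$, the oscillation of $\hat Z$ on that segment is
\[
O\left((m_{2t}\sqrt\delta+\delta_{2t}^{1/4})\sqrt{\lambda'}\right)=O(\delta^{2/5}\sqrt{\lambda'}).
\]
All grid counts are comparable to their nominal means. So replacing $s_a$ by $s_{k+1}$ changes the interpolation by $O((\lambda_p/\lambda')\delta^{2/5}\sqrt{\lambda'})=O(\delta^{2/5}\sqrt{\lambda_p})$. The same holds for $s'_a$. For $t=T$ these bounds follow from the first condition on good records. By the bound on $[x]_t$, the corner values of $\hat Z$ also differ by $O(\delta^{2/5}\sqrt{\lambda_p})$.

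The random part of $\hat F_a(q)$ is a sum of three counts: in the column band, in the row band, and in the box. Each has mean $O(\delta\lambda_p)$. The first two are hypergeometric, and the third comes from two successive hypergeometric samplings. By \eqref{tail}, the fluctuation exceeds $\delta^{2/5}\sqrt{\lambda_p}$ with probability $O(\exp(-c\delta^{-1/10}))$. Only $e^{O(t)}$ points $q$ give different counts, so a union bound finishes the proof.
\end{proof}

Put
\[
R_t=\frac{g_t}{f_t}\cdot\frac{1_{\mathcal S_t}}{P(\mathcal S_t\mid\mathcal F_{t^+},x|_{\G_t})}.
\]
Take conditional expectations scale by scale, starting from $t_0$. For good records we obtain the exact identity
\begin{equation}\label{exact}
E\Big[1\{\dd x+H+H'\ge z\text{ on }\G\}\prod_t\chi_t(x)R_t\ \Big|\ \text{strips}\Big]=e^{\Psi(H+H')}\,\nu_{H+H'}(\chi).
\end{equation}

\head{Proof of Theorem \ref{T2}, usable cuts}

We no longer condition on $\mathcal E$. On one board, consider the cuts
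\[
V_s=V_0+4t_0s,\qquad U_s=L-V_s,\qquad1\le s\le s^*:=T/t_0,
\]
where $V_0\in\tau\ZZ\cap[0.499\ell,0.506\ell]$. Let $D_s$ be the rectangle from the corner of the board to the point with offsets $(t_0,t_0)$ for cut $s$. Put $B_{s,t}=(0,\iota(t-U_s)]\times(0,\iota(t-V_s)]$.

Call $(s,t)$ \emph{regular} at a corner if every subrectangle of $B_{s,4t}$ of the following kind is $t^{14}$-regular: its column endpoints are $0$ or at least $\iota(-U_s-\tau)$, and its row endpoints are $0$ or at least $\iota(-V_s-\tau)$. For $t<T$, call $(s,t)$ \emph{sound} if it is regular at all corners and $Z\ge\delta_t^{1/5}\sqrt\lambda$ on the closed shell of scale $t$ for cut $s$.

Call $s$ a \emph{candidate} if $D_s\cap D_{s+1}$ has no ball, and there is no unsound $(s',t)$ with $s'\le s<s'+t/t_0$.

\begin{Lem}\label{cand}
Given $A$, the following hold with probability $1-O(e^{-c\ell})$.
\begin{enumerate}
\item[(a)] All rectangles are $M$-regular.
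\item[(b)] $Z\ge\delta_T^{1/5}\sqrt\lambda$ wherever $\lambda\ge e^{T/2}$.
\item[(c)] There are at least $3s^*/4$ candidates.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{CM} and correlation, $P(A)\ge e^{-C\ell^2}$. So (a) follows from \eqref{tail}.

\step1 \emph{Small values of $Z$.} A \emph{cell} is a product of two intervals $[\iota(u),\iota(u+\tau)]$ with $u\in\tau\ZZ$. Take a cell on which $\lambda\ge m^4$, with $m$ large, and let $Y$ be the minimum on it of one coordinate of $Z$. Let $\mathcal B$ be an event determined by $F$ off the interior of the surrounding $3\times3$ array of cells. We claim that, for $y\ge0$,
\begin{equation}\label{touch}
P(A,\ \mathcal B,\ Y\le y,\ \text{the four diagonal neighbors are $m$-regular})\le\frac{Cm(y+1)}{\sqrt\lambda}\,P(A\cap\mathcal B).
\end{equation}

Choose crosses of the relevant color in the northwest and southeast neighbors, and exchange their rows. They move to the other two diagonal neighbors. This raises $Y$ by $1$ and preserves $A\cap\mathcal B$. Let $N(y,r)$ count the configurations in $A\cap\mathcal B$ with $Y=y$ whose four counts deviate by at most $r$ more than $m$-regularity allows. The two pairs of opposite neighbors have equal products of areas. So, for $r\le\sqrt\lambda/m$, double counting gives
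\[
N(y,r)\le(1+Cm/\sqrt\lambda)\,N(y+1,r+1).
\]
Hence $N(y,0)\le CN(y+r,r)$ for all such $r$. The sets counted on the right are disjoint, and \eqref{touch} follows. Taking $m=M$ and summing over $O(\ell^2)$ cells proves (b).

\step2 \emph{The cost of a corner.} For $t_0\le t\le T$ we claim that
\begin{equation}\label{cost}
P(A(B_{s,t}))\ge e^{-t^{13}}.
\end{equation}
Every subrectangle of $B_{s,t}$ lies between two members of a net of $e^{O(t)}$ rectangles whose areas differ by at most $n$. By \eqref{tail}, all subrectangles are $t^2$-regular with probability tending to $1$ as $t\to\infty$.

Cover the part of $B_{s,t}$ where $\lambda\ge t^5$ by $O(t^{12})$ rectangles whose endpoints are in ratio $1+O(t^{-5})$. On the event just described, $Z$ oscillates by $O(t^{-1/2}\sqrt\lambda)$ on each of them. By the central limit theorem for hypergeometric variables, $Z\ge\sqrt\lambda$ at a given corner with probability at least $c$. So each of these rectangles has $Z\ge0$ with probability at least $c/2$.

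The rest of $B_{s,t}$ is covered by $O(t)$ southwest rectangles of area $O(t^5n)$. Each has no balls with probability at least $e^{-Ct^5}$. Correlation now gives \eqref{cost}.

\step3 \emph{Unsound pairs.} Fix a corner. Say that $(s,t)$ has \emph{type I} if it is irregular and $(s,4t)$ is regular. Say that it has \emph{type II} if it is regular but the lower bound on its shell fails. Its \emph{shadow} is $[V_s-40t,V_s+40t]$. If (a) holds, an irregular $(s,t)$ gives a pair $(s,4^jt)$ of type I, with $4^jt\le\ell^{1/4}$ and a shadow at least as large. So we need only consider type I at these scales.

Take a family of pairs with disjoint shadows. Given $A$, the probability that they all have one specified type is at most $\prod e^{-ct}$, as we now show.

For type II, apply \eqref{touch} to one pair at a time. Use $m=t^{14}$, sum over the $O(t^2)$ cells meeting the shell, and let $\mathcal B$ describe the remaining pairs.

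For type I, discard the constraints inside all the rectangles $B_{s,16t}$, and rematch these rectangles one at a time. Rematching one does not affect the types of the other pairs. If $(s,4t)$ is regular, then \eqref{mean} shows that the conditional mean of each count relevant to $(s,t)$ is within $1$ of its unconditional mean. There are $e^{O(t)}$ different such counts. By \eqref{tail}, $(s,t)$ is irregular with conditional probability at most $e^{-t^{14}/7}$. By \eqref{cost} and correlation, restoring the constraints costs at most $e^{(16t)^{13}}$ per pair. This proves the bound.

Suppose that the shadows of one type contain $s^*/50$ of the $V_s$. The Vitali covering lemma gives a subfamily with disjoint shadows and $\sum t\ge c't_0s^*$. The probability that such a family exists is at most
\[
e^{-cc't_0s^*/2}\prod_t(1+e^{-ct/2})^{s^*}\le e^{-c''T}.
\]

\step4 \emph{Balls in the overlaps.} Let $\Sigma$ be a set of indices. The event that $D_s\cap D_{s+1}$ has a ball for every $s\in\Sigma$ is negatively correlated with $A$. On this event $\Sigma$ splits greedily into runs served by distinct balls, and there are at most $2^{|\Sigma|}$ such splittings. Any $j$ of the overlaps intersect in area at most $(2e^{-2t_0})^jn$. A first moment bound therefore gives probability at most $(Ce^{-2t_0})^{|\Sigma|}$. Summing over $\Sigma$, at most $s^*/50$ overlaps have a ball, except with probability $e^{-cT}$.

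Three causes at four corners exclude at most $12s^*/50$ indices. This proves (c).
\end{proof}

\head{Proof of Theorem \ref{T2}, the exchange}

We now prove Lemma \ref{key}. Constants may now depend on $t_0$. Take two independent boards, of sizes $n_r=\lfloor e^{L_r}\rfloor$, where
\[
(L_1,L_2)=(L+h,L-h)\qquad\text{or}\qquad(L_1,L_2)=(L,L).
\]
Let $A$ be the event that $Z\ge0$ on both. Put $V_s=\tau\lceil\ell/(2\tau)\rceil+4t_0s$. In both cases, cut $s$ has $V=V_s+h$ on the first board and $V=V_s$ on the second.

\step1 \emph{The tests.} Let $q_s$ be the conditional probability that $Z\ge0$ in the eight rectangles $D_s$, given $F$ off their interiors. Put $\theta_0=(\lceil3e^{3t_0}\rceil!)^{-8(k+1)}$, and let $\theta>0$ be a small constant. An \emph{attempt at $s$} uses fresh randomness and runs as follows.

\emph{Opening test.} Require that no $D_s\cap D_{s+1}$ has a ball. Continue with probability $\theta\min(1,\theta_0/q_s)$. Make a copy of the boards in which the rectangles $D_s$ are rematched uniformly. Require that the copy satisfies $\mathcal E$, and that each intersection of a $D_s$ with a strip has at most $e^{3t_0}$ marks of each color. The remaining tests are applied to each board of the copy.

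\emph{Test $t$}, for $t=t_0,2t_0,\dots,T$ in turn. Require that $H,H'$ satisfy the validity conditions on $\G_t$, and that $\dd x+H+H'\ge z$ there. If $t=T$, require good records. Then pass with probability
\begin{equation}\label{pass}
\chi_t(x)\,e^{\Gamma_{t/2}-\Gamma_t}\,\min\left(1,(1-e^{-t/5})R_t\right).
\end{equation}
Here $\Gamma_T=\Gamma$. For $t<T$, $\Gamma_t$ is the infimum of $\Gamma$ over all cuts and all valid pairs that agree with $(H,H')$ up to scale $t$. In particular $\Gamma_{t_0/2}$ is the overall infimum. By Lemma \ref{gauss}, $0\le\Gamma_t-\Gamma_{t/2}\le Ce^{-ct}$.

Start at $s=1$. After a failed opening test, go to $s+1$. After a failed test $t<T$, go to $s+t/t_0$. In both cases discard the copy. Stop with \emph{success} if all tests are passed. Stop without success if test $T$ fails or $s$ exceeds $s^*$.

\step2 \emph{Given $A$, success has probability $1-O(e^{-c\ell})$.} Fix boards satisfying Lemma \ref{cand}. They have at least $s^*/2$ common candidates. Here a pair is sound if it is sound on both boards, and we count every $(s,T)$ as sound.

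Suppose that $(s,t)$ is sound, that the opening test is passed, and that the rectangles in the definition of regularity are $t^{30}$-regular in the copy. For $t=T$ use all rectangles. Then $[x]_t\le t^{O(1)}\le m_t$, by \eqref{mean} when $t=T$. On a box, the oscillations of the three terms of \eqref{split}, and the loss from using $\underline Z$, are at most $t^{O(1)}\sqrt{\delta_t\lambda_p}$. Since $Z\ge\delta_t^{1/5}\sqrt\lambda$ on the shell, we get $\mathcal S_t$, validity, and $\dd x+H+H'\ge z$ on $\G_t$. For $t=T$ the records are good by Lemma \ref{cand}(a),(b), because $\zeta\sqrt\lambda=O(e^{-0.04\ell})$ in the strips. By Lemma \ref{llt}(a), the probability \eqref{pass} is then positive uniformly and is $1-O(e^{-ct})$.

For a sound $(s,t)$, rematching changes counts by $O(t^{14})$. So the assumption on the copy is automatic once $t$ exceeds a constant. Thus any attempt fails at a given sound scale $t$ with probability at most $C\theta e^{-ct}$.

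Now let $s$ be a common candidate. By \eqref{mean}, after rematching each intersection of strips has mean count close to $1$ for each color. So $\mathcal E$ has probability bounded below independently of $t_0$. By \eqref{tail} and \eqref{mean}, the relevant subrectangles of $D_s$ are $t_0^{29}$-regular with probability tending to $1$ as $t_0\to\infty$. On these events the opening requirements hold, and so does the assumption on the copy at every scale. Hence an attempt at $s$ succeeds with probability at least $c\theta$.

A failure at an unsound scale skips no candidate. The number of indices skipped after failures at sound scales is dominated by a sum of $s^*$ independent variables $N$ with $P(N\ge j)\le C\theta e^{-cj}$ for $j\ge1$. For small $\theta$ this sum is at most $s^*/4$, except with probability $e^{-cs^*}$. Test $T$ ever fails with probability $O(s^*e^{-cT})$. Otherwise an unsuccessful run must fail at $s^*/4$ candidates, which has probability at most $(1-c\theta)^{s^*/4}$. Therefore
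\begin{equation}\label{sum}
P_{n_1}P_{n_2}=\left(1+O(e^{-c\ell})\right)\sum_{s=1}^{s^*}P(A,\text{ success at }s).
\end{equation}

\step3 \emph{Earlier attempts see only the vertical records.} Let $w_s$ be the probability, given the boards, that an attempt is made at $s$.

An attempt at $s'$ that ends at scale $t<T$ uses only columns up to $i_0(1+e^{2t})+O(1)$, where $i_0$ belongs to cut $s'$. So all attempts before $s$ use only marks in the vertical strips of cut $s$. These marks are shallow, since $T\le10^{-4}\ell$. The tests, including the conditional probabilities in them, depend only on the columns, blocks and vertical order of these marks. They do not involve $L_1$ or $L_2$: grid columns have the form $\lfloor e^{V+a}\rfloor$ with $a$ determined by the offset, grid rows are specified block boundaries, and $x$, $g_t$, $\Gamma_t$ are defined through offsets.

Moreover, $w_s$ is unchanged by rematching $D_s$. The only earlier quantity that could be affected is $q_{s'}$, through the order of the marks in $D_{s'}\cap D_{s'+1}$. But $q_{s'}$ is used only when these marks are all crosses, and then their order does not matter.

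So, on $\mathcal E$ for cut $s$, $w_s$ is a function of the two vertical records, and it is the same function in both cases.

\step4 \emph{Factorization.} Let $A'$ be the event that $Z\ge0$ off the interiors of the $D_s$. Let $\Phi$ be the probability that a given copy meets the opening requirements and passes all later tests. Given $F$ off those interiors, the boards and the copy are independent with the same law. Hence
\[
P(A,\text{ success at }s)=\theta\,E\left[w_s1_{A'}\min(q_s,\theta_0)\,\Phi\right].
\]

Suppose that $A'$ holds and $\Phi>0$. Then $D_s$ has at most $3e^{3t_0}$ marks of each color, its central part being controlled by $\chi_{t_0}$. Match each color increasingly in $D_s=(0,a]\times(0,b]$. This gives $F(i,j)=\min(F(i,b),F(a,j))$, so $Z\ge0$ in $D_s$. Therefore $\min(q_s,\theta_0)=\theta_0$.

By \eqref{imply}, we may omit from $A'$ the constraints in the center. By Lemma \ref{llt}, whenever all the factors \eqref{pass} are positive, each minimum in them equals its second argument. Now integrate over the centers using \eqref{exact}. The factors $e^{\Gamma_{t/2}-\Gamma_t}$ multiply to a constant times $e^{-\Gamma}$. By \eqref{Gamma} and Lemma \ref{gauss}(c), each board contributes a constant times
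\[
e^{\Psi(H)+\Psi(H')-\Psi(0)}=\left(1+O(e^{-cT})\right)e^{-\kappa UV}\,e^{\varphi_V(H)}\,e^{\varphi'_U(H')}.
\]

Every remaining factor is a nonnegative function either of the two vertical records or of one horizontal record, and all the records must be good. Given $\mathcal E$, the records are independent. By \eqref{empty} and Lemma \ref{record} we may give them their ideal laws. Writing $U_1=L_1-V_s-h$ and $U_2=L_2-V_s$, we obtain
\begin{equation}\label{factor}
P(A,\text{ success at }s)=\left(1+O(e^{-c\ell})\right)\,\mathsf a_s\,\mathsf b(U_1)\,\mathsf b(U_2)\,e^{-\kappa(U_1(V_s+h)+U_2V_s)}.
\end{equation}
The number $\mathsf a_s\ge0$ and the function $\mathsf b\ge0$ are the same in both cases.

In the first case $(U_1,U_2)=(L-V_s,\,L-h-V_s)$. In the second case these two numbers are exchanged. So $\mathsf b(U_1)\mathsf b(U_2)$ is the same in both, while $U_1(V_s+h)+U_2V_s$ is larger by exactly $h^2$ in the first. By \eqref{sum} and \eqref{factor},
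\[
e^{\Pi(L+h)+\Pi(L-h)}=\left(1+O(e^{-c\ell})\right)e^{-\kappa h^2}e^{2\Pi(L)} .
\]
This proves Lemma \ref{key}, and with it Theorems \ref{T1} and \ref{T2}.\hfill$\square$

\head{Numerics}

This section is an illustration and is not part of the proof. Hammett and Pittel \cite{HP} estimated $P(\pi\le\sigma)$ from $10^9$ random pairs for several values of $n$. Fitting the formula of Theorem \ref{T1} to their values at $n=10,30,90$ gives $\alpha\approx0.57$, $\beta\approx0.08$ and $\gamma\approx1.05$. The fit then matches their other three values to within one percent.

\begin{center}
\begin{tabular}{r|c|c}
$n$&simulation&fitted formula\\ \hline
50&$2.34\cdot10^{-4}$&$2.35\cdot10^{-4}$\\
70&$5.05\cdot10^{-5}$&$5.04\cdot10^{-5}$\\
110&$5.17\cdot10^{-6}$&$5.21\cdot10^{-6}$
\end{tabular}
\end{center}

\noindent These values of $n$ are too small to determine the true constants reliably.

\end{document}
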